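\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Cocycles and fundamental groups of Bernoulli actions]{Cocycle superrigidity and fundamental groups for Bernoulli actions of sofic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\actson}{\curvearrowright}

\begin{document}

\begin{abstract}
We show that a nonamenable sofic group $\Gamma$ has vanishing first $\ell^2$-Betti number if and only if every measurable real-valued cocycle of its Bernoulli action is cohomologous to a homomorphism. If $\Gamma$ has fixed price one, the same conclusion holds for cocycles into any countable residually finite group. Combining the latter result with the rigidity of actions of cost greater than one, we prove that the Bernoulli equivalence relation of every finitely generated, nonamenable, residually finite group has trivial fundamental group.
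\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and let $\Gamma\actson (X,\mu)=([0,1],\mathrm{Leb})^\Gamma$ be its Bernoulli action. A measurable cocycle $c:\Gamma\times X\to G$ is said to \emph{untwist} if $c(g,x)=f(gx)\rho(g)f(x)^{-1}$ for a measurable map $f:X\to G$ and a homomorphism $\rho:\Gamma\to G$. Popa's cocycle superrigidity theorem \cite{Pop07,Pop08} asserts that cocycles into a wide class of groups untwist when $\Gamma$ is an infinite group with Property (T), or a nonamenable product of two infinite groups. This class of targets, denoted by $\mathcal U_{\rm fin}$, contains $\R$ and all countable groups. The theorem leads to orbit equivalence superrigidity and to the computation of invariants such as the fundamental group.

Peterson and Sinclair showed that $\beta_1^{(2)}(\Gamma)>0$ obstructs cocycle superrigidity, and asked whether it is the only obstruction for nonamenable groups \cite{PS12}. The expected characterization is recorded in \cite[Problem IV]{Ioa18}. Since groups of fixed price one have $\beta_1^{(2)}=0$ \cite{Gab02}, they form a natural test case. Popa's theorem has been extended to groups with $L^2$-rigid von Neumann algebra \cite{PS12}, to nonamenable inner amenable groups \cite{TD20}, and across measure equivalence \cite{BT22}. Ding treated circle-valued cocycles of nonamenable exact groups that are not properly proximal \cite{Din22}. Each of these results needs structure beyond the value of $\beta_1^{(2)}$ or of the cost.

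Our first theorem answers the question for real-valued cocycles of sofic groups.

\begin{thm}\label{thm: real}
For a countable nonamenable sofic group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\beta_1^{(2)}(\Gamma)=0$.
\item Every measurable cocycle $\Gamma\times X\to\R$ untwists.
\end{enumerate}
If they hold, then every cocycle into a finitely generated residually torsion-free nilpotent group, such as a free group of finite rank, untwists as well.
\end{thm}

For square integrable cocycles, the equivalence is an easy consequence of the structure of the Koopman representation. The content of the theorem is that no integrability is required. Under an assumption on cost, we reach many more countable targets. Below, $d(\cdot)$ denotes the minimal number of generators.

\begin{thm}\label{thm: cost one}
Let $\Gamma$ be a countable nonamenable sofic group. Suppose that either
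\begin{enumerate}
\item[(a)] $\Gamma\actson X$ has cost one, as is the case when $\Gamma$ has fixed price one, or
\item[(b)] $\inf d(\Gamma')/[\Gamma:\Gamma']=0$, where $\Gamma'$ ranges over the finite index subgroups of $\Gamma$.
\end{enumerate}
Then every cocycle $\Gamma\times X\to\Lambda$ into a countable residually finite group untwists.
\end{thm}

By Kielak's fibring theorem \cite{Kie20}, condition (b) holds for every infinite finitely generated virtually RFRS group with $\beta_1^{(2)}=0$. This includes all virtually compact special groups with $\beta_1^{(2)}=0$.

The crossed product part of our application follows an idea of Ding \cite{Din24}. He obtained a uniqueness theorem for Cartan subalgebras of Bernoulli crossed products by using two sources of rigidity. Properly proximal groups are covered by \cite{BIP21}. For the remaining groups, the \emph{failure} of proper proximality forces Popa's deformation to converge uniformly. For the equivalence relation, there is a similar dichotomy in terms of cost. Actions of finite cost greater than one are covered by \cite{Gab00}, and the proof of Theorem~\ref{thm: cost one} turns the remaining case into uniform convergence of the deformation. The outcome has no hypothesis on cost.

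\begin{thm}\label{thm: fundamental group}
Let $\Gamma$ be a finitely generated, nonamenable, residually finite group. Then the orbit equivalence relation of $\Gamma\actson X$ has trivial fundamental group. If $\Gamma$ is moreover i.c.c.\ and weakly amenable, then $L^\infty(X)\rtimes\Gamma$ has trivial fundamental group.
\end{thm}

The first assertion applies to every finitely generated nonamenable linear group. It was previously available when the cost exceeds one or some $\ell^2$-Betti number is finite and nonzero \cite{Gab00,Gab02}, for the cocycle superrigid groups listed above, and for i.c.c.\ exact groups that are not properly proximal \cite{Din22}.

We comment on the scope of these results. They do not solve \cite[Problem IV]{Ioa18} in full, since we assume soficity and restrict the targets. Our proofs count cocycles on finite graphs. This can be done when the target is finite or when the cocycle equations are linear, and we make no claim about arbitrary countable or compact targets.

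We end the introduction with a sketch of the proofs. A cocycle $c$ and a random labeling of a sofic approximation $V$ produce an approximate cocycle on $V$. We call $c$ \emph{compressible} if, up to gauge transformations and a small error, only $e^{\varepsilon|V|}$ outcomes occur. In Section~\ref{sec: uniform} we show that compressible cocycles untwist. Resampling a small fraction of the labels gives a second cocycle, together with an almost invariant vector that compares the two. By nonamenability, such vectors lie near a subspace of dimension $o(|V|)$. The long range comparison between the two cocycles therefore carries almost no entropy, and concentration of measure forces it to be almost constant. This yields uniform convergence, and Popa's malleability argument applies. In Section~\ref{sec: counting} we derive compressibility from our hypotheses, and in Section~\ref{sec: targets} we enlarge the class of targets.

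The concentration step is a quantitative form of Kerr's theorem that Bernoulli actions of sofic groups have completely positive entropy \cite{Ker14}. The idea of controlling the entropy of a cocycle through a sparse set of edges appears, for Shannon orbit equivalences, in work of Kerr and Li \cite{KL21}. Cost on finite graphs goes back to \cite{Ele07,AN12}.

\section{Preliminaries}

Throughout, $\Gamma$ is countable and nonamenable, $(gx)_h=x_{g^{-1}h}$, and cocycles satisfy $c(gh,x)=c(g,hx)c(h,x)$. By Kesten's theorem we may fix a finite symmetric set $S_0\subset\Gamma$ with
$$r:=\Big\|\frac1{|S_0|}\sum_{s\in S_0}\lambda_s\Big\|<1.$$
Recall that the Koopman representation of a Bernoulli action on mean zero functions is contained in a multiple of the regular representation.

\subsection{Untwisting cocycles}
An \emph{intertwiner} between two cocycles $a,b:\Gamma\times Z\to G$ is a measurable map $\phi:Z\to G$ with $\phi(gz)=a(g,z)\phi(z)b(g,z)^{-1}$. The next two lemmas are versions of arguments of Popa \cite{Pop07}; see also \cite{Fur07}.

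\begin{lem}\label{lem: untwist}
Let $G$ be a Polish group with a compatible bi-invariant metric $d$.
\begin{enumerate}
\item Let $a,b$ be $G$-valued cocycles of a p.m.p.\ action $\Gamma\actson Z$. An intertwiner between their lifts to $Z\times X$ does not depend on the $X$-coordinate.
\item A cocycle $c:\Gamma\times X\to G$ untwists if and only if $c(g,x)$ and $c(g,y)$ have an intertwiner on $X\times X$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The function $d(\phi(z,x),\phi(z,x'))$ is $\Gamma$-invariant, so by weak mixing of $X\times X$ it depends only on $z$. Two independent samples from a probability measure on a separable metric space are arbitrarily close with positive probability. Hence the function vanishes.

(2) If $c$ untwists through $f$, then $f(x)f(y)^{-1}$ is an intertwiner. Conversely, let $\phi$ be an intertwiner. By (1), $\phi(x,y)\phi(y,z)$ does not depend on $y$. Fixing a typical $y$, we get an intertwiner of the form $f(x)f'(z)^{-1}$. Then $f(gx)^{-1}c(g,x)f(x)=f'(gz)^{-1}c(g,z)f'(z)$, so both sides are a.e.\ constant.
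\end{proof}

\subsection{The resampling deformation}
Let $\Omega=X^3$, with its product measure $\nu$. For $\omega=(x,y,\tau)\in\Omega$ and $t\in[0,1]$, define $x^t\in X$ by $x^t_h=y_h$ if $\tau_h\le t$, and $x^t_h=x_h$ otherwise. Approximating by functions of finitely many coordinates shows that $f(x^t)\to f(x)$ in measure as $t\to0$, for every measurable function $f$ on $X$.

If $G$ is a countable group, we view it as the set of point masses in $\cH=\ell^2_\R(G)$. If $G=\T$, we view it as the unit circle in $\cH=\R^2$. In both cases left and right multiplication extend to commuting orthogonal actions on $\cH$. Moreover, a vector at distance less than $1/2$ from $G$ has a unique nearest point in $G$.

\begin{lem}\label{lem: malleability}
Let $G$ be countable or $\T$, and let $c:\Gamma\times X\to G$ be a cocycle. Suppose that for some integer $m\geq1$ and $t=1/m$,
$$\sup_{g\in\Gamma}\|c(g,x)-c(g,x^t)\|_{L^2(\Omega;\cH)}<1/2.$$
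Then $c$ untwists.
\end{lem}
\begin{proof}
The formula $(\pi_g\xi)(g\omega)=c(g,x)\xi(\omega)c(g,x^t)^{-1}$ defines an orthogonal representation on $L^2(\Omega;\cH)$. The closed convex hull of the orbit of the constant function $e$ contains an invariant vector $\xi$, and $\|\xi-e\|_2<1/2$. By ergodicity, $\dist(\xi(\omega),G)$ is a constant smaller than $1/2$. The point $\phi(\omega)\in G$ nearest to $\xi(\omega)$ is therefore an intertwiner between $c(g,x)$ and $c(g,x^t)$.

For $0\le j<m$, let $\theta_j:\Omega\to\Omega$ exchange $x_h$ and $y_h$ whenever $\tau_h\le jt$, and replace each $\tau_h$ by $\tau_h-jt$ modulo $1$. This map preserves $\nu$, commutes with $\Gamma$, and transforms the pair $(x,x^t)$ into $(x^{jt},x^{(j+1)t})$. Thus $(\phi\circ\theta_0)\cdots(\phi\circ\theta_{m-1})$ is an intertwiner between $c(g,x)$ and $c(g,y)$. Now apply the two parts of Lemma~\ref{lem: untwist}.
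\end{proof}

\subsection{Sofic models and concentration}\label{sec: models}
Let $\sigma_n:\Gamma\to\operatorname{Sym}(V_n)$ be a sofic approximation. That is, for $g,h\in\Gamma$ we have $\sigma_n(gh)v=\sigma_n(g)\sigma_n(h)v$, and $\sigma_n(g)v\ne v$ if $g\neq e$, for all but $o(|V_n|)$ points $v$. We write $gv=\sigma_n(g)v$. Norms and inner products of functions on $V_n$ are taken with respect to the uniform probability measure.

We write $\E$ for expectation over a random labeling $x\in[0,1]^{V_n}$ with independent uniform labels. Call a bounded measurable function $f:X\to\R^m$ \emph{local} if it depends on finitely many coordinates, and in that case put
$$f^{[n]}(x)(v)=f\big((x(h^{-1}v))_{h\in\Gamma}\big).$$
A \emph{model} of a bounded measurable function $f$ is a uniformly bounded sequence of functions $f_n=f_n(x):V_n\to\R^m$, measurable in $x$, such that
$$\E\|f_n-k^{[n]}\|^2\to\|f-k\|_2^2\quad\text{for every local }k.$$
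To construct one, take local functions $k_j\to f$ in $L^2$ and set $f_n=k_{j(n)}^{[n]}$, with $j(n)\to\infty$ slowly enough. If $f$ takes values in a compact set, we choose $f_n$ with values in that set.

The following facts are immediate for local functions and pass to the limit. Two models of $f$ differ by $o(1)$ in mean square. Models are compatible with continuous pointwise operations, and $v\mapsto f_n(gv)$ is a model of $x\mapsto f(gx)$. Consequently, identities such as the cocycle relation hold for models up to $o(1)$ in mean square. All of this applies equally to $\Omega$, with labels in $[0,1]^3$.

\begin{lem}\label{lem: concentration}
Let $f$ be a bounded real function of mean zero on $X$ or $\Omega$, and let $\alpha>0$. There is $\delta>0$ with the following property. For every sofic approximation and all nonempty finite sets $\cC_n\subset[-1,1]^{V_n}$ with $\limsup_n|V_n|^{-1}\log|\cC_n|\le\delta$,
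$$\limsup_n\E\max_{u\in\cC_n}|\langle f_n,u\rangle|\le\alpha.$$
\end{lem}
\begin{proof}
After an approximation in $L^2$, we may assume that $f$ depends on $k$ coordinates, $|f|\le C$, and $f_n=f^{[n]}$. Then $\E\langle f_n,u\rangle\to0$ uniformly in $u\in[-1,1]^{V_n}$. Changing one label changes $\langle f_n,u\rangle$ by at most $2Ck/|V_n|$. By the bounded differences inequality \cite{McD89}, $\langle f_n,u\rangle$ deviates from its mean by more than $\alpha/2$ with probability at most $2\exp(-\alpha^2|V_n|/(8C^2k^2))$. A union bound shows that any $\delta<\alpha^2/(8C^2k^2)$ works.
\end{proof}

In particular, the average over $V_n$ of a model of any bounded function converges in probability to the integral of that function.

\section{Compressibility and uniform convergence of the deformation}\label{sec: uniform}

In this section, $G$ is a finite group or $\T$, so that $D=\dim\cH$ is finite. For a finite set $S\subset\Gamma$, we equip $G^{S\times V_n}$ with the metric $d_S(a,b)=\max_{s\in S}\|a(s,\cdot)-b(s,\cdot)\|$. The gauge group $G^{V_n}$ acts isometrically by
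$$(\phi\cdot a)(s,v)=\phi(sv)a(s,v)\phi(v)^{-1}.$$
Given a cocycle $c:\Gamma\times X\to G$, models of the functions $c(s,\cdot)$ form a random element $c_n(x)\in G^{S\times V_n}$.

We say that $c$ is \emph{compressible} if, for every finite $S\supset S_0$ and every $\varepsilon>0$, there are a sofic approximation and finite sets $\cD_n\subset G^{S\times V_n}$ such that
\begin{equation}\label{eq: compressible}
\limsup_n\frac{\log|\cD_n|}{|V_n|}\le\varepsilon,\qquad
\limsup_n\E\, d_S\big(c_n(x),G^{V_n}\cdot\cD_n\big)\le\varepsilon .
\end{equation}

\begin{prop}\label{prop: criterion}
Every compressible cocycle $c:\Gamma\times X\to G$ untwists.
\end{prop}

We first bound the dimension of the space of almost invariant vectors. For $a,a'\in G^{S\times V_n}$ and $s\in S$, define an orthogonal operator on $\ell^2(V_n;\cH)$ by
$$(U_{a,a'}(s)\xi)(sv)=a(s,v)\xi(v)a'(s,v)^{-1}.$$
Let $P_{a,a'}=\frac1{2|S_0|}\sum_{s\in S_0}(U_{a,a'}(s)+U_{a,a'}(s)^*)$, and let $L_{a,a'}$ be its spectral subspace for the interval $[\kappa,1]$, where $\kappa=(1+r)/2$. Note that
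\begin{equation}\label{eq: distance}
\dist(\xi,L_{a,a'})\le\frac2{1-r}\|\xi-P_{a,a'}\xi\|.
\end{equation}

\begin{lem}\label{lem: kesten}
We have $\sup_{a,a'}\dim L_{a,a'}=o(|V_n|)$.
\end{lem}
\begin{proof}
Expand $\Tr(P_{a,a'}^{2k})$ as an average over words of length $2k$. A word contributes at most $D$ times the number of its fixed points in $V_n$. This number is $o(|V_n|)$ unless the word is trivial in $\Gamma$, and the proportion of trivial words is at most $r^{2k}$. Hence, uniformly in $a,a'$,
$$\dim L_{a,a'}\le\kappa^{-2k}\Tr(P_{a,a'}^{2k})\le D\big((r/\kappa)^{2k}+o(1)\big)|V_n|.$$
The lemma follows, since $r<\kappa$ and $k$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: criterion}]
Fix $g\in\Gamma$ and $t\in(0,1]$, and set
$$\psi(\omega)=\langle c(g,x),c(g,x^t)\rangle_\cH,\qquad \eta(t)=\max_{s\in S_0}\|c(s,x)-c(s,x^t)\|_2 .$$
We claim that
\begin{equation}\label{eq: variance}
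\Var(\psi)\le\frac{8\eta(t)}{1-r}.
\end{equation}

Let $\alpha>0$, and take $\delta$ from Lemma~\ref{lem: concentration} for $f=\psi-\int\psi\,d\nu$. Let $0<\varepsilon<\delta/2$, and choose a sofic approximation and sets $\cD_n$ satisfying \eqref{eq: compressible} for $S=S_0\cup\{g\}$.

For $a,a'\in\cD_n$, take an $\varepsilon$-net in the unit ball of $L_{a,a'}$ with at most $(1+2/\varepsilon)^{\dim L_{a,a'}}$ elements. Compose its elements with the nearest point projection of $\cH$ onto its unit ball, and call the resulting set $N_{a,a'}$. This operation does not increase the distance to any $G$-valued function. Put
$$\Psi_{a,a'}(\zeta)(v)=\langle a(g,v)\zeta(v)a'(g,v)^{-1},\zeta(gv)\rangle_\cH,$$
and let $\cC_n\subset[-1,1]^{V_n}$ consist of all $\Psi_{a,a'}(\zeta)$ with $a,a'\in\cD_n$ and $\zeta\in N_{a,a'}$. By Lemma~\ref{lem: kesten}, $\limsup_n|V_n|^{-1}\log|\cC_n|\le2\varepsilon<\delta$.

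Now label $V_n$ by independent triples $(x,y,\tau)$ and form the resampled labeling $x^t$. Both $x$ and $x^t$ have the product distribution. Write $b=c_n(x)$ and $b'=c_n(x^t)$. Then $\psi_n(v)=\langle b(g,v),b'(g,v)\rangle_\cH$ is a model of $\psi$. Set
\begin{align*}
e_n&=d_S(b,G^{V_n}\cdot\cD_n)+d_S(b',G^{V_n}\cdot\cD_n),\\
\eta_n&=\frac1{|S_0|}\sum_{s\in S_0}\|b(s,\cdot)-b'(s,\cdot)\|,
\end{align*}
so that $\limsup_n\E e_n\le2\varepsilon$ and $\limsup_n\E\eta_n\le\eta(t)$.

For a given labeling, choose $\phi,\phi'\in G^{V_n}$ and $a,a'\in\cD_n$ such that $d_S(\phi\cdot b,a)+d_S(\phi'\cdot b',a')=e_n$. Let $\xi(v)=\phi(v)\phi'(v)^{-1}$. For $s\in S$ we have
$$(\phi\cdot b)(s,v)\,\xi(v)\,(\phi'\cdot b')(s,v)^{-1}=\phi(sv)\,b(s,v)b'(s,v)^{-1}\,\phi'(sv)^{-1}.$$
Comparing the right-hand side with $\xi(sv)$, we obtain
$$\|\xi-P_{a,a'}\xi\|\le\eta_n+e_n,\qquad\|\psi_n-\Psi_{a,a'}(\xi)\|\le e_n.$$
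By \eqref{eq: distance}, some $\zeta\in N_{a,a'}$ satisfies $\|\xi-\zeta\|\le 2(\eta_n+e_n)/(1-r)+\varepsilon$. The map $\Psi_{a,a'}$ is $2$-Lipschitz on functions with values in the unit ball of $\cH$. Thus
$$\dist(\psi_n,\cC_n)\le\frac{4(\eta_n+e_n)}{1-r}+2\varepsilon+e_n.$$
With $f_n=\psi_n-\int\psi\,d\nu$, we have $\|f_n\|\le2$, and Lemma~\ref{lem: concentration} gives
$$\Var(\psi)=\lim_n\E\langle f_n,\psi_n\rangle\le\alpha+2\limsup_n\E\dist(\psi_n,\cC_n).$$
Letting $\varepsilon\to0$ and then $\alpha\to0$ proves \eqref{eq: variance}.

Finally, condition on $\tau$ and on all $x_h$ with $\tau_h>t$. The vectors $u=c(g,x)$ and $u'=c(g,x^t)$ are then independent and identically distributed, with conditional mean $m$ and covariance operator $C$. The four terms in
$$\psi=\|m\|^2+\langle u-m,m\rangle+\langle m,u'-m\rangle+\langle u-m,u'-m\rangle$$
are conditionally orthogonal. Hence the conditional variance of $\psi$ is at least $\Tr(C^2)\ge(\Tr C)^2/D$. Since $\|u-u'\|_2^2=2\int\Tr C\,d\nu$, we conclude that
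$$\|c(g,x)-c(g,x^t)\|_2^4\le4D\Var(\psi)\le\frac{32D\,\eta(t)}{1-r}.$$
This bound is independent of $g$ and tends to $0$ with $t$. Lemma~\ref{lem: malleability} completes the proof.
\end{proof}

\section{Counting cocycles with $\ell^2$-Betti numbers and cost}\label{sec: counting}

In this section, $\Gamma$ is sofic and we establish compressibility in two situations. We will use that, for $S\supset S_0$, the graph on $V_n$ with edges $\{v,sv\}$, $s\in S$, has $o(|V_n|)$ components. This holds because $S_0$ generates an infinite group.

\subsection{Real-valued cocycles}
Fix a sofic approximation. For a finite set $T\subset\Gamma$, let $T^{(2)}=\{(g,h)\in T^2\mid gh\in T\}$ and define $\partial_n:\R^{T\times V_n}\to\R^{T^{(2)}\times V_n}$ by
$$(\partial_na)(g,h,v)=a(gh,v)-a(g,hv)-a(h,v).$$
For $f\in\R^{V_n}$, write $(df)(g,v)=f(gv)-f(v)$. On all these spaces we use the Euclidean norm divided by $|V_n|^{1/2}$.

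We need the sofic approximation theorem of Elek and Szab\'o \cite{ES05}. Let $A$ be a matrix over $\Z\Gamma$, and let $A_n$ be the matrix obtained from it through $\sigma_n$. Then the eigenvalue counting measures of $A_n^*A_n$, divided by $|V_n|$, converge weakly to the spectral measure of $A^*A$ over $L\Gamma$. Moreover, their masses at $0$ converge to its mass at $0$.

\begin{lem}\label{lem: dimension}
Suppose $\beta_1^{(2)}(\Gamma)=0$. For every finite $S\subset\Gamma$ and $\delta>0$, there are a finite set $T\supset S$ and $\gamma>0$ such that, for all large $n$:
\begin{enumerate}
\item the space of restrictions to $S\times V_n$ of elements of $\ker\partial_n$ has dimension at most $(1+\delta)|V_n|$;
\item $\partial_n^*\partial_n$ has at most $\delta|V_n|$ eigenvalues in $(0,\gamma^2]$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M_T$ be the right $\Z\Gamma$-module with generators $[g]$, $g\in T$, and relations $[gh]=[g]h+[h]$ for $(g,h)\in T^{(2)}$. The direct limit of these modules is the augmentation ideal $I$, and
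$$\dim_{L\Gamma}(I\otimes_{\Z\Gamma}L\Gamma)=1+\beta_1^{(2)}(\Gamma)-\beta_0^{(2)}(\Gamma)=1.$$
As $T$ grows, the kernels of the maps $(L\Gamma)^S\to M_T\otimes_{\Z\Gamma} L\Gamma$ increase to the kernel of $(L\Gamma)^S\to I\otimes_{\Z\Gamma} L\Gamma$. Dimension is additive and continuous along increasing unions \cite[Chapter 6]{Luc02}. So we may choose $T$ such that the image of $(L\Gamma)^S$ in $M_T\otimes_{\Z\Gamma} L\Gamma$ has dimension less than $1+\delta$. This dimension equals
$$\dim_{L\Gamma}(M_T\otimes_{\Z\Gamma} L\Gamma)-\dim_{L\Gamma}(M_T'\otimes_{\Z\Gamma} L\Gamma),$$
where $M_T'$ is the quotient of $M_T$ by the elements $[s]$, $s\in S$. By the approximation theorem, the two terms are the limits of $|V_n|^{-1}\dim\ker\partial_n$ and $|V_n|^{-1}\dim\{a\in\ker\partial_n\mid a|_{S\times V_n}=0\}$. This proves (1). For (2), choose $\gamma$ so that the limiting spectral measure gives $(0,\gamma^2]$ mass less than $\delta$, and apply the same theorem.
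\end{proof}

The point of the next proof is that we record where a cocycle is large, but never its large values.

\begin{prop}\label{prop: real}
If $\beta_1^{(2)}(\Gamma)=0$ and $c:\Gamma\times X\to\R$ is a measurable cocycle, then $e^{ic}$ is compressible.
\end{prop}
\begin{proof}
Fix a finite set $S\supset S_0$ and $\varepsilon>0$. Let $H$ be the binary entropy function. Recall that for $\theta\le1/2$, the set $V_n$ has at most $e^{H(\theta)|V_n|}$ subsets of size at most $\theta|V_n|$. We choose constants in the following order.
\begin{itemize}
\item Take $\theta\in(0,1/2)$ with $|S|H(\theta)\le\varepsilon/3$ and $4\sqrt\theta\le\varepsilon$. Take $M>0$ with $\mu(|c(s,\cdot)|>M)<\theta$ for all $s\in S$.
\item Take an integer $k\geq1$ and then $\delta>0$ such that, with $R=(4k+1)M\sqrt{|S|}$, we have $(4\delta+1/k)\log(1+4R/\varepsilon)\le\varepsilon/3$.
\item Take $T$ and $\gamma$ from Lemma~\ref{lem: dimension}.
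\item Take $\theta'\in(0,1/2)$ with $|T^{(2)}|\theta'\le\delta$ and $|T^{(2)}|H(\theta')\le\varepsilon/3$. Take $N\ge M$ with $\mu(|c(g,\cdot)|>N)<\theta'/3$ for all $g\in T$.
\end{itemize}

Let $a_n\in\R^{T\times V_n}$ be a model of $c\,1_{\{|c|\le N\}}$. Models of the indicators of the events $|c(s,\cdot)|\le M$ give a random set $W_n\subset S\times V_n$. Changing $a_n$ by $o(1)$ in mean square, we arrange that $|a_n|\le M$ on $W_n$.

Similarly, for $(g,h)\in T^{(2)}$, consider the event that one of $c(gh,x)$, $c(g,hx)$, $c(h,x)$ exceeds $N$ in absolute value. Models of these events give a random set $B_n\subset T^{(2)}\times V_n$. We add to $B_n$ the $o(|V_n|)$ triples with $(gh)v\neq g(hv)$.

Call a pair of sets $(W,B)$ \emph{admissible} if $W$ omits at most $\theta|V_n|$ elements for each $s\in S$, and $B$ has at most $\theta'|V_n|$ elements for each $(g,h)\in T^{(2)}$ and contains all triples with $(gh)v\ne g(hv)$. There are at most $e^{2\varepsilon|V_n|/3}$ admissible pairs, and $(W_n,B_n)$ is admissible with probability tending to one. The cocycle relation gives
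\begin{equation}\label{eq: almost cocycle}
\E\|1_{B_n^c}\partial_na_n\|^2\to0.
\end{equation}

Fix an admissible pair $(W,B)$, with $n$ large. Let $L_B$ be the spectral subspace of $\partial_n^*1_{B^c}\partial_n$ for $[0,\gamma^2]$. It contains $\ker\partial_n$ and all coboundaries $df$. Deleting the rows in $B$ changes $\partial_n^*\partial_n$ by an operator of rank at most $\delta|V_n|$. Hence $\dim L_B\le\dim\ker\partial_n+2\delta|V_n|$, and so
$$\dim L_B|_{S\times V_n}\le(1+3\delta)|V_n|.$$
The coboundaries restricted to $S\times V_n$ form a space of dimension at least $(1-\delta)|V_n|$. Restricting further, we see that the coboundaries have codimension at most $4\delta|V_n|$ in $L_B|_W$.

Next we fix a gauge. View $(s,v)\in W$ as an edge from $v$ to $sv$. In each component of the graph $(V_n,W)$, choose a maximal set of roots at mutual distances greater than $2k$. Breadth-first search from the roots gives a spanning forest whose trees have depth at most $2k$. In a component with several roots, the balls of radius $k$ around them are disjoint and have at least $k$ vertices each. Therefore the number of trees exceeds the number of components by at most $|V_n|/k$.

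For $a\in\R^W$, let $f_a(v)$ be the signed sum of $a$ along the path in the forest from the root to $v$, and put $\Pi a=a-(df_a)|_W$. The map $\Pi$ is linear. Its norm is bounded in terms of $k$ and $|S|$, because the degrees are at most $2|S|$. Also $\|\Pi a\|_\infty\le(4k+1)\|a\|_\infty$. Finally, $\Pi$ sends each coboundary to the coboundary of a function that is constant on trees, and these form a space of dimension at most $|V_n|/k$. Thus
$$\dim\Pi(L_B|_W)\le(4\delta+1/k)|V_n|.$$
By our choice of $k$ and $\delta$, the ball of radius $R$ in this space has an $\varepsilon/2$-net with at most $e^{\varepsilon|V_n|/3}$ elements. For each $b$ in the net, form the element of $\T^{S\times V_n}$ that equals $e^{ib}$ on $W$ and $1$ elsewhere. Let $\cD_n$ be the set of all these elements, as $(W,B)$ varies. Then $|\cD_n|\le e^{\varepsilon|V_n|}$.

Suppose now that $(W_n,B_n)=(W,B)$ is admissible, and put $a=a_n|_W$. Then $\|\Pi a\|\le R$, and
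$$\dist\big(\Pi a,\Pi(L_B|_W)\big)\le\gamma^{-1}\|\Pi\|\,\|1_{B^c}\partial_na_n\|.$$
By \eqref{eq: almost cocycle}, $\Pi a$ lies within $\varepsilon/2$ of the net, up to an error that tends to zero in expectation. On $W$, the gauge transformation $e^{-if_a}$ takes $e^{ia}$ to $e^{i\Pi a}$, and $e^{ia}$ agrees with the model of $e^{ic}$ up to $o(1)$ in mean square. The edges outside $W$ contribute at most $2\sqrt\theta\le\varepsilon/2$ to $d_S$. This proves \eqref{eq: compressible}.
\end{proof}

\subsection{Cocycles into finite groups}
We use Gaboriau's induction formula \cite{Gab00}. If $\cR$ is an ergodic p.m.p.\ equivalence relation and $Z$ is a set of measure $t>0$, equipped with the normalized measure, then
\begin{equation}\label{eq: induction}
\cost(\cR)-1=t\,(\cost(\cR|_Z)-1).
\end{equation}

\begin{prop}\label{prop: finite}
Under either hypothesis of Theorem~\ref{thm: cost one}, every cocycle $c:\Gamma\times X\to G$ into a finite group is compressible.
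\end{prop}
\begin{proof}
Fix a finite set $S\supset S_0$ and $\delta>0$. There is a finite transitive $\Gamma$-set $Q$ such that $\Gamma\actson Q\times X$ has cost less than $1+\delta$. In case (a), take a point. In case (b), take $Q=\Gamma/\Gamma'$ with $d(\Gamma')<\delta[\Gamma:\Gamma']$, and apply \eqref{eq: induction} to $\{\Gamma'\}\times X$.

Truncating a generating graphing, we find a finite set $T\subset\Gamma$, sets $Z_g\subset Q\times X$ for $g\in T$ of total measure less than $1+\delta$, and an integer $\ell$ with the following property. For each $s\in S$ and all $z$ outside a set of measure less than $\delta$, the points $z$ and $sz$ are joined by a path of length at most $\ell$ in the graphing $(g|_{Z_g})_{g\in T}$. Since the action is free, the word read along this path represents $s$ in $\Gamma$.

Given a sofic approximation $(V_n')$, use the product approximation $V_n=Q\times V_n'$. Take models of the functions $1_{Z_g}(q,\cdot)$, and fix one typical labeling of $V_n'$. By Section~\ref{sec: models}, for large $n$ this gives a deterministic set of edges $E_n\subset T\times V_n$ with $|E_n|\le(1+\delta)|V_n|$ and the following property. For each $s\in S$ and all but at most $\delta|V_n|$ points $v$, there is a path in $E_n$ from $v$ to $sv$, of length at most $\ell$, whose word represents $s$. Call these pairs $(s,v)$ good, and fix such a path for each of them.

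Adding an edge for every pair that is not good connects $v$ to $sv$ for all $(s,v)\in S\times V_n$. Hence $(V_n,E_n)$ has at most $(|S|\delta+o(1))|V_n|$ components. A maximal forest $F_n\subset E_n$ therefore satisfies $|E_n\setminus F_n|\le(|S|+2)\delta|V_n|$ for large $n$.

Each map $E_n\to G$ that is trivial on $F_n$ defines an element of $G^{S\times V_n}$: on a good pair take the product along its path, and on the other pairs take $e$. Let $\cD_n$ be the set of these elements, so that
$$\log|\cD_n|\le(|S|+2)\delta|V_n|\log|G|.$$
Now model $c$ on $(S\cup T)\times V_n$ using a random labeling of $V_n$, and apply a gauge transformation that makes the model trivial on $F_n$. Only finitely many words occur in the chosen paths. So the value of the model at a good pair equals the product along its path, apart from an expected number $o(|V_n|)$ of exceptions. This equality is gauge invariant, and thus
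$$\limsup_n\E\,d_S\big(c_n(x),G^{V_n}\cdot\cD_n\big)\le\sqrt{2\delta}.$$
As $\delta$ is arbitrary, $c$ is compressible.
\end{proof}

\section{Some permanence properties of target groups}\label{sec: targets}

Let $\cS$ be the class of countable groups $\Lambda$ such that every cocycle $\Gamma\times X\to\Lambda$ untwists. The following lemma does not use soficity. Its first part is a spectral gap argument in the spirit of \cite{Pop08}.

\begin{lem}\label{lem: targets}
Let $\Lambda$ be a countable group.
\begin{enumerate}
\item If $(N_k)$ is a decreasing sequence of normal subgroups with trivial intersection, and $\Lambda/N_k\in\cS$ for all $k$, then $\Lambda\in\cS$.
\item If $A<\Lambda$ is central and $A,\Lambda/A\in\cS$, then $\Lambda\in\cS$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $c:\Gamma\times X\to\Lambda$ be a cocycle.

(1) Write $c(g,x)N_k=f_k(gx)\rho_k(g)f_k(x)^{-1}$, and put
$$A_k(t)=\{\omega\in\Omega\mid f_k(x)=f_k(x^t)\},\qquad p_k(t)=\nu(A_k(t)).$$
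Whenever $c(s,x)=c(s,x^t)$, we have $\omega\in A_k(t)$ if and only if $s\omega\in A_k(t)$. The spectral gap of $\Gamma\actson\Omega$ therefore gives
$$(1-r)\,p_k(t)(1-p_k(t))\le\max_{s\in S_0}\nu\big(c(s,x)\ne c(s,x^t)\big).$$
The right-hand side is independent of $k$ and tends to $0$ with $t$. So there is $t_0=1/m$ such that $p_k(t)\notin[1/20,19/20]$ for all $k$ and all $t\le t_0$. Each $p_k$ is continuous and $p_k(0)=1$. Hence $p_k(t_0)>19/20$.

On $A_k(t_0)\cap g^{-1}A_k(t_0)$, the elements $c(g,x)$ and $c(g,x^{t_0})$ agree modulo $N_k$. Letting $k\to\infty$, we get $\nu(c(g,x)\neq c(g,x^{t_0}))\le1/10$ for every $g\in\Gamma$. Thus $\|c(g,x)-c(g,x^{t_0})\|_2^2\le1/5$, and Lemma~\ref{lem: malleability} applies.

(2) After replacing $c$ by a cohomologous cocycle, we may assume that $c(g,x)A$ does not depend on $x$. Then $b(g,(x,y))=c(g,x)c(g,y)^{-1}$ is an $A$-valued cocycle of $X\times X\cong X$. So it is cohomologous to a homomorphism $\chi:\Gamma\to A$. Since $b(g,(x,y))b(g,(y,z))=b(g,(x,z))$, the constant cocycle $\chi$ is a coboundary over $X^3$. By Lemma~\ref{lem: untwist}(1), with $Z$ a point, the transfer function is constant and $\chi$ is trivial. Thus $b$ is the coboundary of an $A$-valued function. As $A$ is central, this function is an intertwiner between $c(g,x)$ and $c(g,y)$, and Lemma~\ref{lem: untwist}(2) applies.
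\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm: real}]
Assume (1), and let $c$ be a real-valued cocycle. By Propositions~\ref{prop: real} and~\ref{prop: criterion}, $e^{i\lambda c}$ untwists for every $\lambda\in\R$. Hence $e^{i\lambda(c(g,x)-c(g,y))}$ is a coboundary over $X\times X$ for every $\lambda$. By a theorem of Moore and Schmidt \cite{MS80}, a real-valued cocycle is a coboundary as soon as its composition with every character of $\R$ is one. So $c(g,x)-c(g,y)$ is a coboundary, and $c$ untwists by Lemma~\ref{lem: untwist}(2).

The converse is the Gaussian construction from \cite{PS12}. If $\beta_1^{(2)}(\Gamma)>0$, there is an unbounded cocycle $b:\Gamma\to\ell^2_\R(\Gamma)$ \cite[Corollary 2.4]{PT11}. Realize $X$ with standard Gaussian coordinates. Then $c(g,x)=\sum_hb(g^{-1})(h)x_h$ is a cocycle, and $c(g,\cdot)$ is Gaussian with variance $\|b(g)\|^2$. No choice of constants $\rho(g)$ makes the family $c(g,\cdot)-\rho(g)$ tight. Hence $c$ does not untwist.

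Finally, assume (2). For a $\Z^d$-valued cocycle $c$, there is an $\R^d$-valued intertwiner between $c(g,x)$ and $c(g,y)$. Its class modulo $\Z^d$ is invariant, hence constant. Subtracting a constant makes it $\Z^d$-valued, so $\Z^d\in\cS$. The upper central series of a finitely generated torsion-free nilpotent group has free abelian factors of finite rank. The last assertion of the theorem now follows from the two parts of Lemma~\ref{lem: targets}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: cost one}]
By Propositions~\ref{prop: finite} and~\ref{prop: criterion}, the class $\cS$ contains all finite groups. By Lemma~\ref{lem: targets}(1), it contains all countable residually finite groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: fundamental group}]
Let $\cR$ be the orbit equivalence relation of $\Gamma\actson X$, and suppose that its fundamental group is nontrivial. Then there are a set $Z\subset X$ with $0<\mu(Z)=t<1$ and an isomorphism $\theta:X\to Z$ of $\cR$ onto $\cR|_Z$ that scales the measure by $t$. Since $\Gamma$ is finitely generated, $1\le\cost(\cR)<\infty$. The case $\cost(\cR)>1$ contradicts \eqref{eq: induction}.

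So $\cost(\cR)=1$. Define a cocycle $c:\Gamma\times X\to\Gamma$ by $\theta(gx)=c(g,x)\theta(x)$. As $\Gamma$ is residually finite, it is sofic, and Theorem~\ref{thm: cost one} gives $c(g,x)=f(gx)\rho(g)f(x)^{-1}$. The map $\pi(x)=f(x)^{-1}\theta(x)$ satisfies $\pi(gx)=\rho(g)\pi(x)$. On each of the countably many level sets of $f$, it is injective and scales the measure by $t$. Therefore $\pi(X)$ is a $\rho(\Gamma)$-invariant set with $0<\mu(\pi(X))\le t<1$. Infinite subgroups of $\Gamma$ act ergodically on $X$, so $\rho(\Gamma)$ is finite. Then $\ker\rho$ is infinite, and $\pi$ is a.e.\ constant because it is $\ker\rho$-invariant. This is a contradiction.

Now assume that $\Gamma$ is also i.c.c.\ and weakly amenable, and let $M=L^\infty(X)\rtimes\Gamma$. We distinguish the same two cases as \cite{Din24}. If $\Gamma$ is properly proximal, then $M$ has a unique Cartan subalgebra up to unitary conjugacy \cite[Theorem 1.5]{BIP21}. By \cite{FM77}, the fundamental group of $M$ then equals that of $\cR$, which is trivial. If $\Gamma$ is not properly proximal, we use that weakly amenable groups are exact. By \cite[Theorem 1.3]{Din22}, the Bernoulli crossed product of a nonamenable i.c.c.\ exact group that is not properly proximal has trivial fundamental group.
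\end{proof}

\end{document}
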